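# Symplectic Donaldson invariants and Seiberg–Witten invariants of algebraic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $K$-theoretic Donaldson invariants of a smooth projective surface with $p_g>0$, for the structure group $\mathrm{Sp}_{2n}$, are given by a universal formula in its Seiberg–Witten invariants. The invariants are Euler characteristics on moduli stacks of semistable symplectic complexes. We show that they are independent of the polarization and invariant under deformation.

The main step is an explicit wall-crossing formula that reduces rank $2n$ to rank $2n-2$. Its terms are $K$-theoretic vertex inductions in the sense of Bu. We allow strictly semistable objects, arbitrary tautological insertions, and arbitrary first Betti number.

## 1 Introduction

**1.1.1.** Witten [31] predicted that the Donaldson invariants of a four-manifold are determined by its Seiberg–Witten invariants. The work of Mariño and Moore [25] suggests the same for gauge groups of higher rank; see also Kronheimer [22].

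For algebraic surfaces, Mochizuki [26] expressed tautological integrals over moduli spaces of sheaves through Seiberg–Witten invariants and integrals over Hilbert schemes of points. Göttsche, Nakajima, and Yoshioka [12] deduced Witten's formula in rank two. These theorems concern groups of type A, as do the wall-crossing theories of Joyce [18] and Karpov and Moreira [19].

**1.1.2.** Bu [3] introduced *vertex induction*, together with twisted modules for Joyce vertex algebras, as the expected language of wall-crossing for non-linear moduli stacks. One of his aims was to use such formulae to compute enumerative invariants. He also constructed proper moduli spaces of orthogonal and symplectic complexes [5]; see also [4, §6.2] and DeHority and Latyntsev [7, §6.2].

In this paper, we carry out such a computation for symplectic groups on surfaces. To our knowledge, it gives the first theorem expressing Donaldson-type invariants through Seiberg–Witten invariants for simple groups outside type A.

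**1.1.3. The invariants.** Let $S$ be a connected smooth projective surface over $\mathbb C$, with canonical bundle $K$ and an ample class $H$. Fix a line bundle $N$.

Let $\mathfrak M$ be the derived stack of complexes with an $N$-valued symplectic form defined in §2.2.1. Let $\mathcal M_{n,k}=\mathcal M^H_{n,k}\subset\mathfrak M$ be the slope semistable locus of rank $2n$ and instanton number $k$. It contains the stack of semistable symplectic bundles as an open substack. It is quasi-smooth and has a proper good moduli space, so every perfect complex $F$ defines an integer $\chi(\mathcal M_{n,k},F)$.

Let $E$ be the universal complex, and let $L_1,\dots,L_p$ be line bundles on $S$. A *tautological expression* is a finite recipe with three stages:

- Starting from $E,\mathcal O_S,T_S,N,L_1,\dots,L_p$, take direct sums, shifts, tensor products, duals, and symmetric powers.
- Push the results forward along $\pi\colon S\times\mathfrak M\to\mathfrak M$.
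- Apply the operations of the first stage, and determinants.

Examples include the determinant line bundles used to define $K$-theoretic Donaldson invariants in [11], all $K$-theoretic descendants, and the exterior powers of the cotangent complex.

Write $\mathrm{SW}(\beta)$ for the Seiberg–Witten invariant of $\beta\in\mathrm H^2(S;\mathbb Z)$, normalized as in §3.4.1. Write $\operatorname{Gram}$ for the matrix of intersection numbers of a list of classes.

**1.1.4. Theorem.** *Consider surfaces $S$ with $p_g(S)>0$.*

(i) *For every perfect complex $F$ on $\mathfrak M$, the integer $\chi(\mathcal M^H_{n,k},F)$ is independent of $H$.*

(ii) *For every $n$ and every tautological expression $F$, there is an integer-valued function $\Phi_{n,F}$, independent of the surface, such that*
$$
\chi(\mathcal M_{n,k},F)=\sum_{\beta_1,\dots,\beta_n}\mathrm{SW}(\beta_1)\cdots\mathrm{SW}(\beta_n)\;
\Phi_{n,F}\bigl(k,\ \chi(\mathcal O_S),\ \operatorname{Gram}(K,N,L,L_1,\dots,L_p,\beta_1,\dots,\beta_n)\bigr).
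$$
*Here $L$ is any auxiliary line bundle with $L^2>0$, $H\cdot L>0$, and $H\cdot(2L+N-2K)>0$.*

(iii) *For tautological $F$, these integers are invariant under deformation of $(S,H,N,L_1,\dots,L_p)$. On minimal surfaces of general type, they depend only on $n$, $k$, $F$, $\chi(\mathcal O_S)$, and $\operatorname{Gram}(K,N,L_1,\dots,L_p)$.*

**1.1.5. Rank reduction.** The theorem comes from an explicit formula, Theorem 3.4.4. It writes $\chi(\mathcal M_{n,k},F)$ as a sum of Euler characteristics on $S^{[m]}\times\mathcal M_{n-1,k'}$, weighted by Seiberg–Witten invariants. Each term is a vertex induction along the map $(A,E')\mapsto A\oplus E'\oplus(A^\vee\otimes N)$. A less reduced formula, Theorem 3.3.2, holds on every surface.

**1.1.6. The method.** Following Thaddeus [30] and Mochizuki [26], we add a section and vary a stability parameter until the moduli problem becomes empty. Two difficulties arise in the symplectic case.

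First, a summand $\mathcal O_x^{\oplus j}[-1]$ contributes the group $\mathrm O_j$ to the stabilizer, whatever the polarization. Positive-dimensional stabilizers therefore persist in the chambers, and localization on a Deligne–Mumford master space is not available. We construct $\Theta$-stratifications at each wall and apply Halpern-Leistner's non-abelian localization [15], as Karpov and Moreira [19] do for abelian categories. We never need good moduli spaces for the stacks of pairs. The terms of higher rank vanish as in [26], which we prove using the cosections of Kiem and Li [21].

Second, the recursion ends at a stack of self-dual sheaves of finite length, to which the universality theorem of Ellingsrud, Göttsche, and Lehn [9] does not apply. We prove a replacement in §4. It uses the inclusion–exclusion idea of Li [23] and Rennemo [28]; compare also Okounkov [27, §5.3].

**1.1.7. Scope.** We do not evaluate $\Phi_{n,F}$ in closed form, and we do not treat orthogonal or exceptional groups. Our invariants are defined algebraically, and we do not prove a comparison with gauge theory or with other compactifications.

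**1.1.8. Conventions.** Operations on complexes are derived unless stated otherwise. A line bundle and its first Chern class have the same name. Good moduli spaces and properness refer to classical truncations. Stability conditions are imposed on geometric fibres.

## 2 Symplectic complexes

### 2.1 Perverse bundles

**2.1.1.** A *perverse bundle* on $S$ is a complex $E$ such that $\mathcal H^0(E)$ is a torsion-free coherent sheaf, $\mathcal H^1(E)$ has finite length, and the other cohomology sheaves vanish.

Equivalently, $E$ is perfect of Tor-amplitude $[-1,1]$, and is a vector bundle in degree $0$ away from finitely many points. Indeed, a torsion-free sheaf has projective dimension at most one. Conversely, a sheaf of projective dimension at most one has no non-zero subsheaf of finite length.

The second description shows that being a perverse bundle is an open condition. It is preserved by extensions, direct summands, and the duality
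$$E^\dagger=E^\vee\otimes N .$$

**2.1.2. Lemma.** *Let $E,E'$ be perverse bundles.*

(i) *We have $\operatorname{Ext}^i(E,E')=0$ for $i\notin[0,2]$.*

(ii) *Let $J$ be a torsion-free sheaf. The cone of a map $J\to E$ is a perverse bundle if and only if the map identifies $J$ with a saturated subsheaf of $\mathcal H^0(E)$.*

(iii) *Let $E_R$ be a family of perverse bundles over a discrete valuation ring $R$, with uniformizer $\varpi$ and special fibre $E_0$. Then $\mathcal H^{<0}(E_R)=0$, the sheaf $\mathcal H^0(E_R)$ is flat over $R$, and $\mathcal H^0(E_R)/\varpi\to\mathcal H^0(E_0)$ is injective.*

**Proof.** The only possible negative Ext group is $\operatorname{Hom}(\mathcal H^1(E),\mathcal H^0(E'))$, which vanishes. Serre duality gives the rest of (i). Part (ii) follows from the long exact sequence of cohomology sheaves. For (iii), apply that sequence and Nakayama's lemma to $E_R\xrightarrow{\varpi}E_R\to E_0$. ∎

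**2.1.3. Degrees.** Write $\operatorname{ch}(E)\,e^{-N/2}=(\operatorname{rank}E,\ c,\ -k(E))$, and set $d(E)=H\cdot c\in\frac12\mathbb Z$. Then $d(E^\dagger)=-d(E)$ and $k(E^\dagger)=k(E)$.

We identify subspaces $W$ of the generic fibre of $E$ with saturated subsheaves of $\mathcal H^0(E)$. On such subspaces, $d$ is *supermodular*:
$$d(W)+d(W')\leqslant d(W\cap W')+d(W+W').$$
We call $E$ *semistable* if $d(E)=0$ and $d(W)\leqslant0$ for all $W$.

**2.1.4. Lemma.** *Fix $\delta\geqslant0$. The perverse bundles of a fixed Chern character, with $d(E)=0$ and $d(W)\leqslant\delta$ for all $W$, form a bounded family. If $E$ is semistable, then $k(E)\geqslant0$.*

**Proof.** Let $G$ be the reflexive hull of $\mathcal H^0(E)$. Then
$$k(E)=k(G)+\operatorname{length}(G/\mathcal H^0(E))+\operatorname{length}\mathcal H^1(E).$$
The Harder–Narasimhan factors $G_i$ of $G$ have bounded degrees. The Bogomolov inequality and the Hodge index theorem give
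$$k(G_i)\geqslant-\frac{d(G_i)^2}{2H^2\operatorname{rank}G_i}.$$
This proves the last statement. It also bounds $k(G)$ and both lengths. The sheaves $G$ are then bounded by [17, Theorem 3.3.7]. Hence so are the subsheaves $\mathcal H^0(E)$, and their extensions by $\mathcal H^1(E)[-1]$. ∎

### 2.2 Moduli stacks

**2.2.1. The setting.** A *symplectic complex* is a perverse bundle $E$ with a map $\wedge^2E\to N$ inducing an isomorphism $E\simeq E^\dagger$. Their derived moduli stack $\mathfrak M$ is open in the homotopy fixed locus of the duality on the stack of perfect complexes; see [4, §6.2].

The tangent complex at $E$ is $\mathrm R\Gamma(\operatorname{Sym}^2E\otimes N^{-1})[1]$, a summand of $\operatorname{RHom}(E,E)[1]$. By Lemma 2.1.2(i), $\mathfrak M$ is a quasi-smooth $1$-stack with affine diagonal.

Let $\mathcal M_{n,k}\subset\mathfrak M$ be the semistable locus with $\operatorname{rank}E=2n$ and $k(E)=k$. It is empty for $k<0$.

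**2.2.2. Properness.** Consider the standard Bridgeland stability condition with $B$-field $N/2$ and a large multiple of $H$ as ample class. Up to a shift, the semistable perverse bundles are exactly the objects of its heart with real central charge. They are therefore the Bridgeland semistable objects of one phase.

For a fixed Chern character, their stack has a proper good moduli space by [1, §7]. By [5, Theorems 3.1 and 4.4], so does the fixed locus $\mathcal M_{n,k}$.

The structure sheaf of $\mathcal M_{n,k}$ is bounded, by quasi-smoothness. It follows that perfect complexes on it have finite-dimensional cohomology, and that pushforward along $P\times\mathcal M_{n,k}\to P$ preserves perfect complexes.

**2.2.3. Rank zero.** The objects of $\mathcal M_{0,k}$ are complexes $T[-1]$, where $T$ has length $k$ and carries a non-degenerate symmetric pairing $\operatorname{Sym}^2T\to N[2]$. This definition makes sense on any smooth surface. On $\mathbb A^2$, the classical truncation is the quotient by $\mathrm O_k$ of the scheme of commuting pairs of symmetric $k\times k$ matrices.

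### 2.3 Pairs

**2.3.1.** Fix $n\geqslant1$, a number $k$, and a line bundle $L$. Let $\mathcal P$ be the derived stack of triples $(E,V,s)$, where

- $E$ is a symplectic complex of rank $2n$ with $k(E)=k$;
- $V$ is a one-dimensional vector space;
- $s\colon V\otimes L^{-1}\to E$ is a non-zero map.

We call these *pairs*, and usually omit $V$. Since $\mathcal H^0(E)$ is torsion-free, $s$ is non-zero at the generic point of $S$.

**2.3.2. Lemma.** *The stack $\mathcal P$ is quasi-smooth.*

**Proof.** Its tangent complex at $(E,s)$ is the cone of
$$\mathbb C\oplus\mathrm R\Gamma(\operatorname{Sym}^2E\otimes N^{-1})\longrightarrow V^{-1}\otimes\mathrm R\Gamma(E\otimes L).\tag{2.3.2.1}$$
Both terms lie in degrees $[0,2]$, so we need surjectivity on $\mathrm H^2$. The Serre dual map is
$$\mathrm H^0(E\otimes N^{-1}L^{-1}K)\longrightarrow\mathrm H^0(\operatorname{Sym}^2E\otimes N^{-1}K),\qquad u\longmapsto s\cdot u .$$
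A non-zero $u$ is generically non-zero, and the symmetric product of two non-zero vectors is non-zero. So this map is injective. ∎

**2.3.3. Stability.** For a subspace $W$ of the generic fibre and a number $\delta\geqslant0$, set
$$\epsilon(W)=[s\in W]+[s\in W^\perp]-1,\qquad \theta_\delta(W)=d(W)+\delta\,\epsilon(W),$$
where a bracket equals $1$ if its condition holds and $0$ otherwise.

Each bracket is supermodular, so $\theta_\delta$ is supermodular. Away from finitely many points, we have $E/W^\perp\simeq W^\dagger$. Since $d(E)=0$, this gives
$$\theta_\delta(W^\perp)=\theta_\delta(W).$$

A pair is *$\delta$-semistable* if $\theta_\delta(W)\leqslant0$ for all $W$. Let $\mathcal P_\delta\subset\mathcal P$ be the locus of such pairs.

**2.3.4. Specialization.** Consider a family of pairs over a discrete valuation ring $R$, and a saturated subsheaf $W$ over the fraction field. Set $W_R=W\cap\mathcal H^0(E_R)$.

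The quotient $\mathcal H^0(E_R)/W_R$ is flat over $R$. By Lemma 2.1.2(iii), the special fibre $W_0$ is therefore a subsheaf of $\mathcal H^0(E_0)$, with the same Chern character as $W$. Both incidence conditions on $s$ pass to the limit. Thus the saturation $\overline W_0$ satisfies
$$d(\overline W_0)\geqslant d(W),\qquad\epsilon(\overline W_0)\geqslant\epsilon(W).\tag{2.3.4.1}$$

**2.3.5. Lemma.** *The locus $\mathcal P_\delta$ is an open substack of finite type. It is empty for $\delta>H\cdot(L+N/2)$.*

**Proof.** Given a family over a scheme of finite type, stratify the base so that the cohomology sheaves are flat. A destabilizing subsheaf has $d(W)>-\delta$. By Grothendieck's lemma [17, Lemma 1.7.9], the saturated subsheaves with this property are parametrized by a scheme of finite type. So the unstable locus is constructible. It is closed by (2.3.4.1).

A $\delta$-semistable pair has $d(W)\leqslant\delta$ for all $W$, so Lemma 2.1.4 gives boundedness.

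Finally, the line $W$ spanned by $s$ is isotropic, because the form is alternating. Hence $\theta_\delta(W)\geqslant d(L^{-1})+\delta$. ∎

**2.3.6. Lemma.** *Suppose that*
$$H\cdot(2L+N-2K)>0,\qquad 2n\,\chi(\mathcal O_S)+n\,(L+\tfrac N2)\cdot(L+\tfrac N2-K)-k>0.\tag{2.3.6.1}$$
*Then $\mathrm R\Gamma(\mathcal P_0,F)\simeq\mathrm R\Gamma(\mathcal M_{n,k},F)$ for every perfect complex $F$ on $\mathcal M_{n,k}$.*

**Proof.** The map $p\colon\mathcal P_0\to\mathcal M_{n,k}$ is the derived projectivization of $\pi_*(E\otimes L)$.

The space $\mathrm H^2(E\otimes L)$ is dual to $\operatorname{Hom}(LNK^{-1},E)$. It vanishes for semistable $E$, by the first inequality. Thus $\pi_*(E\otimes L)$ is locally a complex $\mathcal O^a\to\mathcal O^b$ in degrees $0$ and $1$. By Riemann–Roch, the second inequality says that $a>b$.

Locally, $\mathcal P_0$ is then the derived zero locus of a section of $\mathcal O(1)^b$ on $\mathbb P^{a-1}$. The bundles $\mathcal O(-i)$ with $1\leqslant i\leqslant b$ are acyclic. The Koszul complex therefore shows that $\mathcal O\to p_*\mathcal O$ is an isomorphism. ∎

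## 3 Wall-crossing

### 3.1 Non-abelian localization

**3.1.1.** Let $\mathcal X$ be a quasi-smooth derived stack of finite type over $\mathbb C$, with affine diagonal. A *$\Theta$-stratum* is an open and closed substack of $\operatorname{Filt}(\mathcal X)=\operatorname{Map}(\mathbb A^1/\mathbb G_m,\mathcal X)$ on which the forgetful map to $\mathcal X$ is a closed immersion. Its *centre* $\mathcal Z\subset\operatorname{Grad}(\mathcal X)$ consists of the associated graded points.

The signs of the weights give a decomposition
$$\mathbb T_{\mathcal X}|_{\mathcal Z}=\mathbb T_{\mathcal Z}\oplus\nu'\oplus\nu'',$$
where $\nu'$ is tangent to the stratum and $\nu''$ is normal to it.

We use the following theorem of Halpern-Leistner [15], in the form stated in [14, Theorem 2.1].

**3.1.2. Theorem.** *Suppose that $\mathcal X^\circ$ is obtained from $\mathcal X$ by successively removing finitely many $\Theta$-strata, whose centres $\mathcal Z_\tau$ have proper good moduli spaces. Let $F$ be a perfect complex on $\mathcal X$. Then $\mathrm R\Gamma(\mathcal X,F)$ is finite-dimensional if and only if $\mathrm R\Gamma(\mathcal X^\circ,F)$ is. In that case,*
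$$\chi(\mathcal X,F)=\chi(\mathcal X^\circ,F)+\sum_\tau\chi\bigl(\mathcal Z_\tau,\ F\otimes\operatorname{Sym}(\nu'^\vee\oplus\nu'')\otimes\det(\nu'')[-\operatorname{rank}\nu'']\bigr).$$

### 3.2 The unstable strata

**3.2.1. The setting.** Fix $\delta\in\frac12\mathbb Z_{\geqslant0}$ and a sign $\pm$. If the sign is $-$, assume that $\delta>0$. Write $\theta=\theta_\delta$.

Since $\theta$ takes values in $\frac12\mathbb Z$, we have $\mathcal P_{\delta\pm1/4}\subset\mathcal P_\delta$. A $\delta$-semistable pair lies outside $\mathcal P_{\delta\pm1/4}$ if and only if some $W$ satisfies $\theta(W)=0$ and $\epsilon(W)=\pm1$.

For a $\delta$-semistable pair, set
$$\mathcal L^+=\{W:\theta(W)=0,\ s\in W\},\qquad\mathcal L^-=\{W:\theta(W)=0,\ s\notin W^\perp\}.$$

**3.2.2. Lemma.** *The set $\mathcal L^\pm$ has a least element $J$, which is non-zero. The pair lies outside $\mathcal P_{\delta\pm1/4}$ if and only if $J$ is isotropic. In that case, $\epsilon(J)=\pm1$.*

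We call $J$ the *canonical subsheaf*, and $(\operatorname{rank}J,k(J))$ the *type* of the pair.

**Proof.** Suppose that $\theta(W)=\theta(W')=0$. Supermodularity and semistability force $\theta(W\cap W')=\theta(W+W')=0$. So $\mathcal L^+$ is closed under intersection.

If $\delta>0$, equality must also hold in the supermodular inequality for $[s\in W^\perp]$. Hence $\mathcal L^-$ is closed under intersection as well. Both sets contain the whole generic fibre and do not contain $0$. This gives $J$.

The conditions $\theta(W)=0$ and $\epsilon(W)=\pm1$ say exactly that $W$ and $W^\perp$ both belong to $\mathcal L^\pm$. If they hold, then $J\subset W\cap W^\perp$ is isotropic. Conversely, if $J\subset J^\perp$, they hold for $W=J$. ∎

**3.2.3. Isotropic reduction.** Let $(E,s)$ be any pair, and let $J\subset\mathcal H^0(E)$ be saturated and generically isotropic.

The complex $\wedge^2J$ lies in degrees $\leqslant0$. So the space of maps $\wedge^2J\to N$ is discrete, and a map that vanishes generically is zero. The restriction of the form to $J$ thus has a unique null-homotopy. The same argument applies to a flat family over a discrete valuation ring.

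We obtain a self-dual filtration $J\to(E/J)^\dagger\to E$, with graded pieces
$$J,\qquad E',\qquad J^\dagger .$$
Applying Lemma 2.1.2(ii) twice shows that $E'$ is a perverse bundle, and hence a symplectic complex.

If $\epsilon(J)=1$, set $A=J$. If $\epsilon(J)=-1$, set $A=J^\dagger$. In either case, $s$ induces a non-zero map $L^{-1}\to A$, which we also call $s$.

**3.2.4. Linear pairs.** Let $P_\delta^\pm(r,c)$ be the derived moduli space of perverse bundles $A$ with a non-zero map $s\colon L^{-1}\to A$, where
$$\operatorname{rank}A=r,\qquad d(A)=-\delta,\qquad k(A)=c,$$
subject to the following condition.

- For the sign $+$: the complex $J=A$ is a sheaf, all its subsheaves have $d\leqslant0$, and its proper saturated subsheaves containing $s$ have $d<-\delta$.
- For the sign $-$: the complex $J=A^\dagger$ is a sheaf, its subsheaves annihilated by $s^\dagger\colon J\to LN$ have $d\leqslant0$, and its proper saturated subsheaves have $d<\delta$.

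The first condition is stability of pairs in the sense of Lin [24], for a linear stability polynomial with leading coefficient $\delta+\frac14$. The second is stability of framed modules in the sense of Huybrechts and Lehn [16], for leading coefficient $\delta-\frac14$.

Indeed, in both cases the weighted slope of the whole object is $1/(4r)$. Since $d\in\frac12\mathbb Z$, the slope inequalities reduce to those above. Equality cannot occur for a non-zero subsheaf of smaller rank, so semistability equals stability.

By the main theorems of [24] and [16], semistable objects of either kind with fixed Hilbert polynomial have a projective moduli space, which is fine on the stable locus. Thus, for each Chern character, $P_\delta^\pm(r,c)$ is a derived scheme with projective truncation.

**3.2.5. Lemma.** *In §3.2.3, suppose that $\epsilon(J)=\pm1$. The following are equivalent.*

(a) *The pair $(E,s)$ is $\delta$-semistable, with canonical subsheaf $J$.*

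(b) *The complex $E'$ is semistable, and $(A,s)\in P_\delta^\pm(\operatorname{rank}J,k(J))$.*

**Proof.** The condition on $(A,s)$ says that $\theta(J)=0$, that $\theta(W)\leqslant0$ for $W\subset J$, and that this inequality is strict if $W\neq J$ and $\epsilon(W)\neq0$.

For $J\subset W\subset J^\perp$, we have $\epsilon(W)=\epsilon(J)$, and hence $\theta(W)=\theta(J)+d(W/J)$. So, given $\theta(J)=0$, semistability of $E'$ says that $\theta\leqslant0$ on these subspaces. Thus (a) implies (b).

Assume (b). Take any $W$, and put $W_1=W+J$. Apply supermodularity to $(W,J)$ and then to $(W_1,J^\perp)$. Using the symmetry of $\theta$, we get
$$\theta(W)\leqslant\theta(W\cap J)+\theta(W_1\cap J^\perp)+\theta(W_1^\perp\cap J)\leqslant0 .$$
So the pair is $\delta$-semistable. The strict inequalities show that $J$ is minimal in $\mathcal L^\pm$. ∎

**3.2.6. Theorem.** *The stack $\mathcal P_{\delta\pm1/4}$ is obtained from $\mathcal P_\delta$ by successively removing finitely many $\Theta$-strata. Their centres are the non-empty stacks among*
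$$\mathcal Z_{r,c}=P_\delta^\pm(r,c)\times\mathrm B\mathbb G_m\times\mathcal M_{n-r,\,k-2c},\qquad1\leqslant r\leqslant n .$$
*They have proper good moduli spaces. If $z$ is the standard character of $\mathbb G_m$, the universal pair on $\mathcal Z_{r,c}$ has*
$$V=z,\qquad E=zA\oplus E'\oplus z^{-1}A^\dagger .$$

**Proof.** *The strata.* Give $J,E',J^\dagger$ the weights $1,0,-1$, and give $V$ the weight $\pm1$. A graded pair with these weights is the same as the data $(A,s)$, $V$, and $E'$. The conditions defining $\mathcal Z_{r,c}$ are open. By Lemma 3.2.5, it is therefore an open substack of $\operatorname{Grad}(\mathcal P_\delta)$.

The sheaves $J$ that occur are saturated subsheaves of fixed degree in a bounded family. By Grothendieck's lemma, they have finitely many Chern characters. So there are finitely many non-empty centres. They have proper good moduli spaces by §§2.2.2 and 3.2.4.

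For $\tau=(r,c)$, let $\mathcal S_\tau\subset\operatorname{Filt}(\mathcal P_\delta)$ be the preimage of $\mathcal Z_\tau$. It is open and of finite type. By the Rees construction, it parametrizes pairs with a filtration as in §3.2.3 satisfying Lemma 3.2.5(b). Its geometric points therefore correspond bijectively to the pairs of type $\tau$ outside $\mathcal P_{\delta\pm1/4}$.

Order the types lexicographically. Let $\mathcal X_\tau\subset\mathcal P_\delta$ be the complement of the images of the strata of smaller type. Inductively, it is open. Both $\mathcal S_\tau$ and $\mathcal Z_\tau$ map into it. The forgetful map $\operatorname{Filt}(\mathcal X_\tau)\to\mathcal X_\tau$ is representable and separated [13, §1.1]. We show that $\mathcal S_\tau\to\mathcal X_\tau$ is proper and unramified.

*Properness.* Take a family in $\mathcal X_\tau$ over a discrete valuation ring, with a lift of its generic point to $\mathcal S_\tau$. Extend $J$ to $J_R$ as in §2.3.4.

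By (2.3.4.1) and semistability, we have $\theta(\overline J_0)=0$ and $d(\overline J_0)=d(J)$. We also have $\epsilon(\overline J_0)=\pm1$; for the sign $-$, this uses $\delta>0$. So the special fibre lies outside $\mathcal P_{\delta\pm1/4}$, and its canonical subsheaf is contained in $\overline J_0$.

The quotient $\overline J_0/J_0$ has finite length, and
$$k(\overline J_0)=c-\operatorname{length}(\overline J_0/J_0).$$
The type of the special fibre is thus at most $\tau$, with equality only if $J_0$ is its canonical subsheaf. Smaller types have been removed, so equality holds. By §3.2.3, $J_R$ extends the filtration. For the sign $+$, the map $s$ factors through $J_R$ by construction. This verifies the valuative criterion.

*Unramifiedness.* Every filtration specializes to a split one, so it suffices to check this at points of $\mathcal Z_\tau$. There the relative tangent complex is $\nu''[-1]$; see [15, §2.1].

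The space $\mathrm H^{-1}(\nu'')$ consists of the infinitesimal automorphisms of the pair that lower the weights. Such an automorphism is determined by its components $J\to E'$ and $J\to J^\dagger$. The automorphism group is reduced, since we are in characteristic zero, and it preserves the canonical subsheaf $J$. Hence its Lie algebra preserves $J$, and both components vanish.

A proper, unramified, universally injective representable morphism is a closed immersion. Finally, $\mathcal S_\tau$ is proper over $\mathcal X_\tau$, so it is also closed in $\operatorname{Filt}(\mathcal X_\tau)$. ∎

### 3.3 Vertex induction

**3.3.1.** Let $A$ be a family of perverse bundles over a base $P$, and let $E'$ be the universal complex on $\mathcal M_{n',k'}$. On $P\times\mathcal M_{n',k'}$, define the $K$-theory class
$$
\begin{aligned}
\nu={}&z^{-1}\pi_*(E'\otimes L)+z^{-2}\pi_*(A^\dagger\otimes L)\\
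&-\pi_*\Bigl(\bigl(z^2\operatorname{Sym}^2A+z\,A\otimes E'+z^{-1}A^\dagger\otimes E'+z^{-2}\operatorname{Sym}^2A^\dagger\bigr)\otimes N^{-1}\Bigr).
\end{aligned}
$$
By (2.3.2.1), this is the normal class of the centres in Theorem 3.2.6.

Let $\nu_+$ and $\nu_-$ be its parts of positive and negative degree in $z$, and set
$$\Gamma^\pm=(-1)^{\operatorname{rank}\nu_\mp}\det(\nu_\mp)\cdot\operatorname{Sym}(\nu_\mp+\nu_\pm^\vee).$$
Thus $\Gamma^+$ and $\Gamma^-$ are the expansions of $1/{\wedge_{-1}}(\nu^\vee)$ at $z=\infty$ and $z=0$, respectively.

For a perfect complex $F$ on $\mathfrak M$, define
$$F_A^\pm=[z^0]\ \Bigl(F(zA\oplus E'\oplus z^{-1}A^\dagger)\cdot\Gamma^\pm\Bigr).\tag{3.3.1.1}$$
Here $F(-)$ denotes pullback along the classifying map, and $[z^0]$ takes the constant term. Over a quasi-compact base, this is a finite sum of classes of perfect complexes.

The expression in brackets in (3.3.1.1) is the transpose of Bu's $K$-theoretic vertex induction [3, §5.2] for the stack of pairs, expanded at $\infty$ or $0$ instead of at $1$. The second line of $\nu$ is the normal class defining his twisted module. The first line comes from the section.

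**3.3.2. Theorem.** *Let $S$ be any smooth projective surface, let $n\geqslant1$, and assume (2.3.6.1). For every perfect complex $F$ on $\mathfrak M$, we have*
$$\chi(\mathcal M_{n,k},F)=\sum_{\delta\geqslant0}C^+_\delta-\sum_{\delta>0}C^-_\delta,\qquad
C_\delta^\pm=\sum_{r,c}\chi\bigl(P_\delta^\pm(r,c)\times\mathcal M_{n-r,\,k-2c},\ F_A^\pm\bigr),$$
*where $\delta\in\frac12\mathbb Z$ and all sums are finite.*

**Proof.** For the sign $\pm$, the part of $\nu$ tangent to the strata is $\nu_\pm$. Theorems 3.1.2 and 3.2.6 give
$$\chi(\mathcal P_\delta,F)=\chi(\mathcal P_{\delta\pm1/4},F)+C^\pm_\delta .$$
All these Euler characteristics are defined, by descending induction from the empty stacks in Lemma 2.3.5. Therefore
$$\chi(\mathcal P_\delta,F)-\chi(\mathcal P_{\delta+1/2},F)=C_\delta^+-C^-_{\delta+1/2}.$$
Sum over $\delta$ and apply Lemma 2.3.6. ∎

### 3.4 Seiberg–Witten invariants

**3.4.1.** Assume now that $p_g(S)>0$, and fix $0\neq\sigma\in\mathrm H^0(K)$.

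Let $\operatorname{Div}_\beta$ be the Hilbert scheme of effective divisors of class $\beta\in\mathrm H^2(S;\mathbb Z)$. It has a virtual class, with virtual tangent complex $\mathrm R\Gamma(\mathcal O_D(D))$. Let $\mathrm{SW}(\beta)$ be the degree of this class if the virtual dimension is zero, and let it be zero otherwise. By Dürr, Kabanov, and Okonek [8] and Chang and Kiem [6], this is the Seiberg–Witten invariant of the canonical spin$^c$ structure twisted by $\beta$.

We use three facts about a quasi-smooth derived scheme $P$ with projective truncation.

- *Virtual Riemann–Roch* [10, 20]. For perfect $G$, we have $\chi(P,G)=\int_{[P]^{\mathrm{vir}}}\operatorname{ch}(G)\operatorname{td}(\mathbb T_P)$.
- *Siebert's formula* [29]. The virtual class depends only on the classical scheme and the $K$-theory class of the virtual tangent complex.
- *Cosection localization* [21]. Given a map from the obstruction sheaf to $\mathcal O$, the virtual class is supported where this map fails to be surjective.

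The second part of the next lemma is the argument of [6].

**3.4.2. Lemma.** *The derived schemes $P_\delta^\pm(r,c)$ are quasi-smooth, and their virtual classes vanish for $r\geqslant2$.*

*The class $[\operatorname{Div}_\beta]^{\mathrm{vir}}$ is a zero-cycle of degree $\mathrm{SW}(\beta)$. It vanishes unless $\beta$ is the class of a divisor $D$ with $0\leqslant D\leqslant\operatorname{div}\sigma$.*

**Proof.** At $(A,s)$, the tangent complex $\mathbb T$ is the cone of $\operatorname{RHom}(A,A)\to\mathrm R\Gamma(A\otimes L)$. There is an exact sequence
$$\mathrm H^1(\mathbb T)\longrightarrow\operatorname{Ext}^2(A,A)\longrightarrow\mathrm H^2(A\otimes L)\longrightarrow\mathrm H^2(\mathbb T)\longrightarrow0 .$$
The Serre dual of the second map is
$$\operatorname{Hom}(A,L^{-1}K)\longrightarrow\operatorname{Hom}(A,A\otimes K),\qquad u\longmapsto s\circ u.$$
Since $A^\vee$ is a perverse bundle, a non-zero $u$ is generically non-zero. So this map is injective, and $\mathrm H^2(\mathbb T)=0$.

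The trace to $\mathrm H^2(\mathcal O_S)$, followed by pairing with $\sigma$, defines a cosection of the obstruction sheaf. By the exact sequence, it vanishes at $(A,s)$ if and only if $\sigma\cdot\mathrm{id}_A=s\circ u$ for some $u$. The right side has generic rank at most one, so this is impossible for $r\geqslant2$.

The same calculation applies to $\operatorname{Div}_\beta$, with $A=\mathcal O(D)\otimes L^{-1}$. There the cosection vanishes exactly when $D\leqslant\operatorname{div}\sigma$. This is a finite set of divisors. ∎

**3.4.3. Rank one.** Suppose that $\mathrm{SW}(\beta)\neq0$, and choose a line bundle $\mathcal O(\beta)$ of this class. Let $Z\subset S\times S^{[m]}$ be the universal subscheme. Define
$$
\begin{aligned}
A^+&=I_Z\otimes\mathcal O(\beta)\otimes L^{-1},&\qquad O^+&=\pi_*\mathcal O_Z(\beta),\\
A^-&=I_Z^\vee\otimes\mathcal O(\beta)\otimes L^{-1},& O^-&=\bigl(\pi_*\mathcal O_Z(K-\beta)\bigr)^\vee .
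\end{aligned}
$$
Both $O^+$ and $O^-$ are vector bundles of rank $m$ on $S^{[m]}$.

**3.4.4. Theorem.** *Let $p_g(S)>0$ and $n\geqslant1$, and assume (2.3.6.1). For every perfect complex $F$ on $\mathfrak M$, we have*
$$
\chi(\mathcal M_{n,k},F)=\sum_\beta\mathrm{SW}(\beta)\sum_{m\geqslant0}\chi\Bigl(S^{[m]}\times\mathcal M_{n-1,k'},\ \ F^+_{A^+}\cdot{\wedge_{-1}}(O^+)^\vee-F^-_{A^-}\cdot{\wedge_{-1}}(O^-)^\vee\Bigr),
$$
*where*
$$k'=k+(\beta-L-\tfrac N2)^2-2m .$$
*Only the finitely many terms with $\mathrm{SW}(\beta)\neq0$ and $k'\geqslant0$ contribute.*

**Proof.** In each term of Theorem 3.3.2, push forward to $P=P_\delta^\pm(r,c)$. By §2.2.2, this gives the class $G$ of a perfect complex. For $r\geqslant2$, we have $\chi(P,G)=0$ by Lemma 3.4.2 and virtual Riemann–Roch.

Let $r=1$. A flat family of torsion-free sheaves of rank one has the form $I_Z\otimes M$, where $M$ is its determinant.

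For the sign $+$, the section gives a divisor $D$ containing $Z$, and $A\otimes L=I_Z(D)$. The corresponding part of the classical scheme $P$ is the zero locus of the tautological section of $\pi_*\mathcal O_Z(D)$ on $\operatorname{Div}_\beta\times S^{[m]}$.

For the sign $-$, the map $I_Z\otimes M\to LN$ extends uniquely to $M$. This also holds in families, since $Z$ has relative codimension two. It gives a divisor $D$ with $A\otimes L=I_Z^\vee(D)$. The corresponding part of $P$ is all of $\operatorname{Div}_\beta\times S^{[m]}$.

Define $O^\pm$ on this product using the universal divisor. In both cases, Serre duality gives
$$[\mathbb T_P]=[\pi_*(A\otimes L)]-[\pi_*(A^\vee\otimes A)]=[\mathbb T_{\operatorname{Div}_\beta}]+[T_{S^{[m]}}]-[O^\pm].$$
Compare $P$ with the derived zero locus of the tautological section of $O^+$, or of the zero section of $O^-$. By Siebert's formula, its virtual class pushes forward to
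$$e(O^\pm)\cap\bigl([\operatorname{Div}_\beta]^{\mathrm{vir}}\times[S^{[m]}]\bigr).$$

The class $G$ depends only on $A$, so it extends to $\operatorname{Div}_\beta\times S^{[m]}$. Apply virtual Riemann–Roch, Lemma 3.4.2, and the identity $e(O)/\operatorname{td}(O)=\operatorname{ch}({\wedge_{-1}}O^\vee)$. The contribution becomes
$$\mathrm{SW}(\beta)\cdot\chi\bigl(S^{[m]},\ G|_D\cdot{\wedge_{-1}}(O^\pm)^\vee\bigr).$$
This Euler characteristic is defined with any line bundle of class $\beta$ in place of $\mathcal O(D)$. It is independent of that choice because $\operatorname{Pic}^\beta(S)$ is connected.

We have $c=m-\frac12(\beta-L-N/2)^2$, which gives the value of $k'$. Finally, $\mathrm{SW}(\beta)\neq0$ implies $H\cdot\beta\leqslant H\cdot K$. Hence $\delta=H\cdot(L+N/2-\beta)$ is positive by (2.3.6.1), and every such $\beta$ occurs with both signs. ∎

## 4 Universality

### 4.1 Natural sheaves

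**4.1.1.** In this section, a *family* is a smooth quasi-projective morphism $U\to B$ of relative dimension two, with $B$ smooth and quasi-projective, together with a fixed number of line bundles $M_i$ on $U$. Its fibres may be disconnected. We write $U^d$ for the fibre power over $B$.

A *map of families* $f\colon U'\to U$ consists of a map $B'\to B$, an étale map $U'\to U\times_BB'$, and identifications of the line bundles.

A *natural sheaf on $d$ points* consists of the following data:

- for each family, a coherent sheaf $\mathcal F_U$ on $U^d$, flat over $B$;
- for each map $f$, an isomorphism $(f^d)^*\mathcal F_U\simeq\mathcal F_{U'}$ over the open set of tuples whose distinct entries have distinct images.

These isomorphisms must be compatible with composition.

For a partition $\rho$ of $\{1,\dots,d\}$, let $\Delta_\rho\colon U^{|\rho|}\to U^d$ be the corresponding diagonal, where $|\rho|$ is the number of blocks.

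**4.1.2. Lemma.** *Let $\mathcal F$ be a natural sheaf. There are polynomials $c_\rho$ in the Chern classes of $T_S$ and $M_i$ on the factors of $S^{|\rho|}$, independent of the surface $S$, such that*
$$\operatorname{ch}(\mathcal F_S)=\sum_\rho(\Delta_\rho)_*\,c_\rho\quad\text{in }\mathrm H^\bullet(S^d;\mathbb Q).$$

**Proof.** Order partitions by refinement, with Möbius function $\mu$ and greatest element $\hat1$. Fix a family and put $X=U^d$. For $x\in X$, let $\gamma(x)$ be the partition recording which entries of $x$ coincide.

For a partition $\alpha$, take one copy of $U$ for each block, and form their disjoint union. Placing the $i$-th point in the copy labelled by its block identifies $X$ with an open and closed subset of the $d$-th power of this union. Let $\mathcal F_\alpha$ be the resulting sheaf on $X$. Thus $\mathcal F_{\hat1}=\mathcal F_U$.

Comparing both with $\mathcal F_{\alpha\wedge\alpha'}$, naturality identifies $\mathcal F_\alpha$ and $\mathcal F_{\alpha'}$ over the open set
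$$\{x:\alpha\wedge\gamma(x)=\alpha'\wedge\gamma(x)\}.$$
These identifications satisfy the cocycle condition, as one sees by passing to triple meets. Gluing copies of $X$ along these open sets gives a smooth, non-separated scheme $\widetilde X$, a local isomorphism $\widetilde X\to X$, and a coherent sheaf $\widetilde{\mathcal F}$.

This sheaf is perfect. It has a functorial Chern character, because the stack of perfect complexes has topological realization $\mathrm{BU}\times\mathbb Z$ [2].

Work in the analytic topology. Let $Q$ be the sheaf of $\mathbb Q$-vector spaces on $X$ freely generated by the local sections of $\widetilde X\to X$. Since this map is a local homeomorphism,
$$\mathrm H^j(\widetilde X;\mathbb Q)=\operatorname{Ext}^j_X(Q,\mathbb Q).$$
Each $\alpha$ gives a global section $[\alpha]$ of $Q$, and $\operatorname{ch}(\widetilde{\mathcal F})$ sends it to $\operatorname{ch}(\mathcal F_\alpha)$.

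Set
$$\xi_\rho=\sum_{\alpha\leqslant\rho}\mu(\alpha,\rho)\,[\alpha],\qquad\text{so that}\quad\sum_\rho\xi_\rho=[\hat1].$$
The germ of $[\alpha]$ at $x$ depends only on $\alpha\wedge\gamma(x)$. If $\gamma(x)\not\geqslant\rho$, Weisner's identity for Möbius functions gives
$$\sum_{\alpha\leqslant\rho,\ \alpha\wedge\gamma(x)=\lambda}\mu(\alpha,\rho)=0\qquad\text{for every }\lambda .$$
So $\xi_\rho$ is supported on the image of $\Delta_\rho$. Applying $\operatorname{ch}(\widetilde{\mathcal F})$ gives a cohomology class with support there. By the Thom isomorphism, it is a class $c_\rho\in\mathrm H^\bullet(U^{|\rho|};\mathbb Q)$. These classes satisfy the required decomposition.

It remains to show that $c_\rho$ is universal. Its construction uses only partitions $\alpha\leqslant\rho$. It therefore makes sense with a different family $U_b\to B$ for each block $b$ of $\rho$. Given a section of each $U_b$, we may pull it back to a class on $B$. By flatness, this class commutes with base change. The original class on $S^{|\rho|}$ is the case $B=S^{|\rho|}$, $U_b=S\times B$, with the tautological sections.

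Deform each $U_b$ to the normal bundle of its section. This gives families with sections over $B\times\mathbb A^1$, so the class on $B$ does not change. We are reduced to the case where each $U_b$ is a vector bundle with its zero section, and the line bundles are pulled back from $B$.

In that case, the construction is a characteristic class of vector bundles on smooth quasi-projective varieties. By Jouanolou's trick, it is determined by its values on products of Grassmannians. It is thus a polynomial in Chern classes in each degree. ∎

### 4.2 Stacks of points

**4.2.1.** Fix non-negative integers $m_1,\dots,m_n,k_0$, and assume that $N$ is one of the line bundles $M_i$. Put
$$\mathcal Y(S)=S^{[m_1]}\times\dots\times S^{[m_n]}\times\mathcal M_{0,k_0}.$$
Define tautological expressions on $\mathcal Y(S)$ as in §1.1.3, using the line bundles $M_i$ and the universal complexes $\mathcal O_{Z_1},\dots,\mathcal O_{Z_n},E$.

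Call such an expression *local* if each complex that is pushed forward becomes zero when all the universal complexes are replaced by zero.

**4.2.2. Theorem.** *For a local tautological expression $F$, the integer $\chi(\mathcal Y(S),F)$ is a universal polynomial in $K^2$, $\chi(\mathcal O_S)$, $K\cdot M_i$, and $M_i\cdot M_j$.*

**Proof.** Define $\mathcal Y(U)$ in the same way for any family $U\to B$, using objects with finite support over the base. Since $F$ is local, it defines a perfect complex on $\mathcal Y(U)$.

Put $d=k_0+\sum m_i$. Let $h\colon\mathcal Y(U)_{\mathrm{cl}}\to\operatorname{Sym}^d_BU$ be the support map, and let $q\colon U^d\to\operatorname{Sym}^d_BU$ be the quotient map. Set
$$\mathcal G^{ij}_U=\mathrm R^ih_*\mathcal H^j(F).$$
We claim that the underived pullbacks $q^*\mathcal G_U^{ij}$ are natural sheaves.

First take $U=\mathbb A^2$. The $\mathrm O_{k_0}$-invariant functions on the scheme in §2.2.3 are generated by traces of monomials in the two matrices. These are functions of the support cycle. So the good moduli space is a closed subscheme of $\operatorname{Sym}^{k_0}\mathbb A^2$. The Hilbert–Chow maps are proper, so the sheaves $\mathcal G^{ij}_{\mathbb A^2}$ are coherent. By quasi-smoothness, only finitely many are non-zero.

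Next, let $f\colon U'\to U$ be étale over $B$. Consider the open set of cycles on whose support $f$ is injective. There $\operatorname{Sym}^df$ is étale, and $f$ identifies the formal neighbourhoods of the supports. Pushforward along $f$ therefore identifies $\mathcal Y(U')$ with the pullback of $\mathcal Y(U)$ over this open set. The identification respects duality and local expressions. Flat base change gives the corresponding isomorphisms for $\mathcal G^{ij}$.

Finally, every finite subset of a fibre of $U$ has a neighbourhood on which the $M_i$ are trivial, and which admits an étale map to $\mathbb A^2\times B$ that is injective on the subset. Thus $q^*\mathcal G_U^{ij}$ is locally pulled back from $(\mathbb A^2)^d$. In particular, it is coherent, flat over $B$, and compatible with base change. This proves the claim.

For any coherent sheaf $\mathcal G$ on $\operatorname{Sym}^dS$, we have $(q_*q^*\mathcal G)^{\mathfrak S_d}=\mathcal G$. Hence
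$$\chi(\mathcal Y(S),F)=\frac1{d!}\sum_{i,j}(-1)^{i+j}\sum_{g\in\mathfrak S_d}\operatorname{tr}\bigl(g\mid\mathrm R\Gamma(S^d,q^*\mathcal G_S^{ij})\bigr).$$

The fixed locus of $g$ is a diagonal $S^e$. The $g$-eigensheaves of $\mathcal Tor_l(q^*\mathcal G^{ij},\mathcal O_{S^e})$ are natural sheaves on $e$ points, by the same local description. The holomorphic Lefschetz formula expresses each trace through integrals of their Chern characters against universal polynomials in the Chern classes of $T_S$. Lemma 4.1.2 and Noether's formula complete the proof. ∎

### 4.3 Proof of the main theorem

**4.3.1. Proof of Theorem 1.1.4(i).** We use induction on $n$. The stack $\mathcal M_{0,k}$ does not depend on $H$.

Let $n\geqslant1$, and let $H,H'$ be two ample classes. Choose $L$ satisfying (2.3.6.1) for both, and apply Theorem 3.4.4.

Only finitely many weights of $F$ occur over $S^{[m]}\times(\mathcal M^H_{n-1,k'}\cup\mathcal M^{H'}_{n-1,k'})$. Keeping these weights in (3.3.1.1) gives a single class on $S^{[m]}\times\mathfrak M$ that restricts to both integrands. Push it forward to $\mathfrak M$ and apply the induction hypothesis. ∎

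**4.3.2. Proof of Theorem 1.1.4(ii).** By *numerical data* we mean the arguments of $\Phi_{n,F}$.

Every positive power $L^a$ satisfies the first inequality in (2.3.6.1). Since $L^2>0$, it satisfies the second for large $a$. Choose the least $a\geqslant1$ for which the second holds. This choice depends only on numerical data.

Apply Theorem 3.4.4 with $L^a$. In $K$-theory, we may replace $I_Z$ by $\mathcal O\oplus\mathcal O_Z[1]$. The integrand is then a tautological expression in $\mathcal O_Z$ and $E'$, with $L$ and $\mathcal O(\beta)$ as additional line bundles.

To extract the coefficient of $z^0$, one needs only the expression $F$ and the ranks of finitely many complexes $\pi_*(-)$. These ranks give the signs and the weights of the determinants. By Riemann–Roch, they depend only on $m$ and numerical data.

Push forward along $S^{[m]}$ and repeat, choosing the power of $L$ in the same way at each step. By base change, after $n$ steps we obtain
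$$\chi(\mathcal M_{n,k},F)=\sum_{\beta_1,\dots,\beta_n}\ \prod_{i=1}^n\mathrm{SW}(\beta_i)\sum_{m_1,\dots,m_n}\chi\bigl(S^{[m_1]}\times\dots\times S^{[m_n]}\times\mathcal M_{0,k_0},\ F'\bigr).\tag{4.3.2.1}$$
The finite range of the inner sum, the number $k_0$, and the tautological expression $F'$ in each term are determined by $n$, $F$, and numerical data.

Consider a complex that is pushed forward in $F'$. Expanding tensor products and symmetric powers of direct sums splits it into two summands. One is pulled back from $S$. The other vanishes when the universal complexes are set to zero.

The pushforward of the first summand is constant. Its class is an integer determined by numerical data. Substituting these integers turns $F'$ into a local expression. By Theorem 4.2.2, the inner sum in (4.3.2.1) depends only on numerical data. It defines $\Phi_{n,F}$. ∎

**4.3.3. Proof of Theorem 1.1.4(iii).** In a smooth polarized family, take $L$ to be a fixed large power of $H$. The Seiberg–Witten invariants and the intersection numbers are locally constant, so (ii) gives deformation invariance.

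On a minimal surface of general type with $p_g>0$, the only non-zero Seiberg–Witten invariants are $\mathrm{SW}(0)=1$ and $\mathrm{SW}(K)=(-1)^{\chi(\mathcal O_S)}$; see [6, 8]. Given two such surfaces with the same numbers, take $L=K^a$ on both, with the same sufficiently large $a$. The two sums in (ii) then agree term by term. ∎

## 5 An example

**5.1.1. Rigid bundles on a K3 surface.** Let $S$ be a K3 surface, and suppose that $N^2=-6$ and $H\cdot N>0$. For $k=3n/2$, the bundle $L=\mathcal O_S$ satisfies (2.3.6.1).

Only $\beta=0$ contributes to Theorem 3.4.4. The terms with $m>0$ vanish, because $O^\pm$ then has a trivial summand. So $k'=3(n-1)/2$, and the recursion ends at a point.

For a rational function of $z$, let $R_z$ denote its constant term at $\infty$ minus its constant term at $0$. Using $\chi(\mathcal O_S)=2$ and $\chi(N^{-1})=-1$, we obtain
$$\chi(\mathcal M_{n,3n/2},\mathcal O)=R_{z_1}\cdots R_{z_n}\Biggl(\ \prod_{i=1}^n\frac1{1-z_i^{-2}}\ \prod_{j<i}\frac{(1-z_j/z_i)^2}{1-(z_iz_j)^{-1}}\Biggr).$$
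For $n=1,2,3$, the values are $1,1,0$.

These values can be checked directly. For generic $H$, the only semistable object is $E_0\otimes\mathbb C^n$, where $E_0$ is the rigid stable bundle with Mukai vector $(2,N,-1)$. Its stabilizer is $\mathrm O_n$, its tangent space is zero, and its obstruction space is $\mathfrak o_n^\vee$. Thus
$$\chi(\mathcal M_{n,3n/2},\mathcal O)=\sum_i(-1)^i\dim(\wedge^i\mathfrak o_n)^{\mathrm O_n},$$
which is again $1,1,0$ for $n=1,2,3$.
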